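\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\JJ}{\mathrm{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\rr}{\,\|\,}

\title{Exponential sums over very small multiplicative subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is $c>0$ such that exponential sums over any multiplicative subgroup of $\F$ of order at least $\exp((\log p)^{1-c})$ exhibit cancellation. Bourgain's theorem requires order at least $p^{C/\log\log p}$. The underlying result is a sum-product estimate whose cost, for subgroups of order $p^\delta$, is polynomial rather than exponential in $1/\delta$. The main new tool is an entropy that ignores a prescribed set of errors and still obeys the Shannon inequalities.
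\end{abstract}
\maketitle

\section{Introduction and statement of main results}

\subsection{Introduction}

Many applications of the sum-product phenomenon rest on two statements. The first says that boundedly many sums and products of a small set fill up the ambient field. The second says that $B+xB$ is much larger than $B$ for some $x$ in a prescribed small set. Over the reals these are due to Bourgain \cite{B10}, and O'Regan, Shmerkin and Wang \cite{OSW} recently found short proofs based on the method of Edgar and Miller \cite{EM}. Over $\F$ they go back to \cite{BKT,BGK}. There they lead to the theorem of Bourgain, Glibichuk and Konyagin that every multiplicative subgroup of order $p^\delta$ is equidistributed.

The weak point of these arguments is their dependence on the size of the set. They are iterative, and each round multiplies the number of summands. Over $\F$, the bound of Glibichuk and Konyagin \cite{GK} for the number of copies of a subgroup $H$ of order $p^\delta$ needed to cover the field is $O(4^{1/\delta})$. For the same reason, the estimates for $\sum_{x\in H}e(\xi x/p)$ stop at Bourgain's threshold \cite{B09}
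\[
|H|\ge p^{C/\log\log p};
\]
see \cite{Sh} for explicit exponents and \cite{Kow} for a recent account. For much smaller subgroups, Konyagin \cite{Kon} obtained a bound that improves on the trivial one by a factor tending to $1$. Montgomery, Vaughan and Wooley \cite{MVW} conjectured that there is cancellation as soon as $|H|/\log p\to\infty$.

In this paper we make the dependence on $1/\delta$ polynomial in the prime field setting. As a result, the threshold for $\log|H|$ drops from $\log p/\log\log p$ to $(\log p)^{1-c}$.

The difficulty is that the sumsets of $H$ might behave like balls in the ring of integers of a number field of large degree, with $H$ playing the part of the roots of unity. Such balls grow slowly under addition. (Number fields of large degree are also behind the counterexamples in \cite{BSSZ}.) In a genuine number field one can exploit the congruence $\sum x_i^\ell\equiv(\sum x_i)^\ell \pmod\ell$, as Dobrowolski \cite{Dob} did. But we have no ring of integers, and written out in full the congruence has far too many terms. We therefore build an approximate substitute for the ring of integers modulo $\ell$, and verify the congruence there in polynomially many steps.

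The construction uses the entropy method of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. We take from them the fibring inequality, the near independence of row and column sums, and the use of the entropic Balog--Szemer\'edi--Gowers lemma of \cite{Tao}. We organise these as a polarisation process in the sense of Ar\i kan \cite{Ar}. Our sets are closed under addition only up to errors, like the rough approximate groups of Gowers and Long \cite{GL}, and \S\ref{sec.rough} shows that the entropy method survives such errors.

\subsection{Main results}

Throughout, $p$ is a large prime, and
\[
n=\log p,\qquad \eta=\exp(-(\log n)^4),\qquad d=\lceil(\log n)^2\rceil .
\]
We write $mA$ for the $m$-fold sumset of $A$ and $A^{(m)}$ for its $m$-fold product set. Even to estimate sums over subgroups, we need to work with the following approximate subgroups. A \emph{tower} of height $D$ is a chain $\Gamma_0\supset\dots\supset\Gamma_D\ni1$ of subsets of $\F^*$, each stable under $x\mapsto-x$ and $x\mapsto1/x$, such that
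\[
\Gamma_{t+1}^{(\lfloor1/\eta\rfloor)}\subset\Gamma_t,\qquad |\gamma\Gamma_t\setminus\Gamma_t|\le\eta|\Gamma_t|\quad\text{for all }\gamma\in\Gamma_{t+1}.
\]
A \emph{$\delta$-tower} is a tower of height $5d$ with $|\Gamma_{5d}|\ge p^\delta$. The main example is $\Gamma_t=\pm H$ for all $t$, where $H$ is a subgroup of order at least $p^\delta$.

Our first result finds an arithmetic progression that is far longer than the number of summands used to build it. This is what rules out the number field picture.

\begin{theorem}\label{thm.ap}
There are $c,C_0>0$ such that for each $K\in\mathbb N$ there is $\delta_0>0$ with the following property. Let $(\Gamma_t)$ be a $\delta$-tower with $n^{-c}\le\delta\le\delta_0$. Then there is $w\in\F^*$ such that, for every integer $1\le a\le\delta^{-K}$, the element $aw$ is a sum of at most $\delta^{-C_0}$ elements of $\Gamma_1$.
\end{theorem}

From this we deduce a projection estimate. The gain given by the usual sum-product arguments is $p^{c\delta}$, whereas here it hardly depends on $\delta$.

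\begin{theorem}\label{thm.growth}
There is $c>0$ with the following property. Let $(\Gamma_t)$ be a $\delta$-tower with $n^{-c}\le\delta\le c$, and let $B\subset\F$ have size $p^\sigma$, where $\delta\le\sigma\le3/4$. Then there is $\gamma\in\Gamma_0$ such that
\[
|B+\gamma B|\ge p^{c\min\{\sigma,\ \sqrt\sigma/\log(1/\delta)\}}|B|.
\]
\end{theorem}

This gives a polynomial bound in Waring's problem modulo $p$.

\begin{corollary}\label{cor.waring}
There are $c,C>0$ such that, if $p$ is large and $H\le\F^*$ has order at least $p^\delta$ with $n^{-c}\le\delta\le1/2$, then $NH=\F$ for some $N\le\delta^{-C}$.
\end{corollary}

Our principal result is the following. We write $e_p(x)=e^{2\pi ix/p}$.

\begin{theorem}\label{thm.main}
There is $c>0$ such that the following hold for all large primes $p$.
\begin{enumerate}[\rm(i)]
\item If $H\le\F^*$ and $|H|\ge\exp((\log p)^{1-c})$, then
\[
\max_{\xi\in\F^*}\Bigl|\sum_{x\in H}e_p(\xi x)\Bigr|\le\exp(-(\log p)^c)\,|H|.
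\]
The same is true if $H=\{g,g^2,\dots,g^N\}$ is a geometric progression of that size.
\item Let $A\subset\F^*$ and $B\subset\F$ have size at least $\exp((\log p)^{1-c})$, and suppose that $|AA|\le\exp((\log p)^c)|A|$. Then, for all weights $|a_x|,|b_y|\le1$,
\[
\Bigl|\sum_{x\in A}\sum_{y\in B}a_xb_y\,e_p(xy)\Bigr|\le\exp(-(\log p)^c)\,|A||B|.
\]
\end{enumerate}
\end{theorem}

The point of Theorem \ref{thm.main} is its range: for fixed $\delta$, the power saving of \cite{BGK} is stronger. We make no attempt to compute $c$.

\section{Preliminaries}

\subsection{Notation}

Implicit constants in $\lesssim$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise. Logarithms are natural. For a set $A$, the notation $mA$ with $m$ a positive integer always means a sumset, and the dilate is written $m\cdot A$. Dilates by field elements $\gamma,\xi$ are written $\gamma A$, $\xi A$. For a random variable $X$, the notation $aX$ always means a dilate. Random variables take finitely many values, probability spaces are enlarged whenever convenient, and $\HH$ and $\II$ denote Shannon entropy and mutual information.

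\subsection{Additive combinatorics}

We use three results on finite nonempty subsets of an abelian group. The first two can be found in \cite[\S2.3, Corollary 6.29 and Theorem 2.29]{TV}.

\begin{lemma}[Pl\"unnecke--Ruzsa inequalities]\label{lem.ruzsa}
We have $|A-C||B|\le|A-B||B-C|$ and $|A+B||A||B|\le|A-B|^3$. If $|A+A|\le K|A|$, then $|iA-jA|\le K^{i+j}|A|$.
\end{lemma}

\begin{proposition}[Balog--Szemer\'edi--Gowers]\label{prop.bsg}
Let $K,K'\ge1$. Suppose that at least $|A|^2/K$ pairs in $A^2$ have their difference in a set of size at most $K'|A|$. Then there is $A'\subset A$ with $|A'|\gtrsim|A|/K$ and $|A'-A'|\lesssim(KK')^{O(1)}|A'|$.
\end{proposition}

It will matter that the density of $A'$ does not depend on $K'$.

\begin{theorem}[Sanders {\cite[Theorem 1.1]{San}}]\label{thm.sanders}
If $|A+A|\le K|A|$ with $K\ge2$, then $2A-2A$ contains a proper symmetric coset progression of rank $O(\log^6K)$ and size at least $\exp(-O(\log^7K))|A|$.
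\end{theorem}

\subsection{Channels}

A \emph{channel} on a finite abelian group $G$ is a $G$-valued random variable $X$ together with another random variable $W$, its \emph{side information}. We identify two channels if the random measure $\operatorname{law}(X\mid W)$ has the same distribution for both. The \emph{distance} between two channels is the total variation distance between these distributions. A channel is \emph{symmetric} if $-X=X$ as channels. We write $(X\mid\Omega)$ for the channel obtained by adding $\Omega$ to the side information.

All entropies, informations and independence statements are conditional on the side information of the channels involved, which we omit from the notation. Unless we say otherwise, different channels in a sum are independent and have independent side information. We write $X^{*m}$ for the sum of $m$ such copies of $X$.

The \emph{average} of $X$ over a member $\Gamma_t$ of a tower is the channel $(\gamma X\mid\gamma)$, where $\gamma$ is uniform in $\Gamma_t$. Each element of $\Gamma_{t+1}$ moves it by distance at most $\eta$. If each element of $\Gamma_t$ moves $X$ by at most $x$, then the average is within $x$ of $X$.

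\subsection{Rough entropy}\label{sec.rough}

Let $\cN_1\subset\cN_2\subset\cdots$ be symmetric subsets of $G$ containing $0$, with $\cN_a+\cN_b\subset\cN_{a+b}$. An \emph{$a$-rounding} of $X$ is any random variable $\hat X$ with $\hat X-X\in\cN_a$. For arbitrary random variables $A,B$, put
\[
\JJ_a(B;X\mid A)=\min\{\II(B;\hat X\mid A):\hat X\text{ is an $a$-rounding of }X\}.
\]
An optimal rounding can always be generated from $(X,A,B)$ with fresh randomness.

\begin{lemma}\label{lem.chain}
$\JJ_{3a}(B,B';X\mid A)\le\JJ_a(B;X\mid A)+\JJ_a(B';X\mid A,B)\le\JJ_a(B,B';X\mid A)$.
\end{lemma}
\begin{proof}
The second inequality follows from the usual chain rule. For the first, let $X_1$ be optimal for $\JJ_a(B';X\mid A,B)$. Draw $X_2$ afresh from the law of $X$ given $(X_1,A,B)$. Then $X_2-X_1\in\cN_a$, and $(X_2,A,B)$ has the law of $(X,A,B)$. Generate $X_3$ from $(X_2,A,B)$ by a rule that is optimal for $\JJ_a(B;X\mid A)$. This is a $3a$-rounding of $X$, and $\II(B';X_3\mid A,B)\le\II(B';X_1\mid A,B)$ by data processing.
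\end{proof}

For independent $Z,Y$, set $\psi_a(Z;Y)=\JJ_a(Z;Z+Y)$. Adding an independent variable to $Y$ cannot increase this quantity; this is the Kaimanovich--Vershik inequality \cite{KV}. If $(Z,Z')$, $Y$ and $Y'$ are independent, then rounding $Z+Y$ and $Z'+Y'$ separately gives
\begin{equation}\label{eq.dep}
\psi_{2a}(Z+Z';Y+Y')\le\psi_a(Z;Y)+\psi_a(Z';Y').
\end{equation}
Here $Z$ and $Z'$ may be dependent. If $Z,Z',Y$ are independent, Lemma \ref{lem.chain} gives
\begin{equation}\label{eq.tri}
\psi_{3a}(Z;Y)\le\psi_{3a}(Z+Z';Y)\le\psi_a(Z;Z'+Y)+\psi_a(Z';Y).
\end{equation}

We remove the changes of radius by passing to a limit. Fix a nonprincipal ultrafilter on $\mathbb N$, a sequence of groups $G_i$ with sets $\cN_{a,i}$, and numbers $\beta_i>0$. A random variable now means a sequence of random variables, and $\II$ means the ultralimit of the mutual informations divided by $\beta_i$. A \emph{rounding} is a sequence of $a$-roundings for some fixed $a$. Define $\JJ$ and $\psi$ as before, taking the infimum over all roundings. Lemma \ref{lem.chain} becomes an exact chain rule in $[0,\infty]$, and \eqref{eq.dep}, \eqref{eq.tri} hold without subscripts. We identify channels at distance $o(\beta_i/\log|G_i|)$, since $\psi$ does not distinguish them.

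Fix a symmetric reference channel $P$ with $\psi(P;P)<\infty$, independent of everything else. We consider only variables with $\psi(X;P)<\infty$. By \eqref{eq.dep}, \eqref{eq.tri} and the chain rule, this class is closed under sums, negation and conditioning. The \emph{rough entropy} is
\[
h(X\mid A)=\JJ(X;X+P\mid A)-\JJ(P;X+P\mid A)\in[-\infty,\infty).
\]
It depends only on the channel $(X\mid A)$.

\begin{lemma}\label{lem.h}
The value $h(X\mid A)$ does not change if $X$ is replaced by a rounding of $\pm X+f(A)$. Moreover,
\begin{equation}\label{eq.h}
h(X\mid A,B)=h(X\mid A)-\JJ(B;X\mid A).
\end{equation}
In particular, $h(X\mid A)-\II(B;X\mid A)\le h(X\mid A,B)\le h(X\mid A)$.
\end{lemma}
\begin{proof}
We omit $A$. For any $B$ we have $\JJ(X;X+P)=\JJ(X,B;X+P)$, since a rounding generated from $(X,P)$ is independent of $B$ given $X$. Taking $B=\hat X$, and noting that $X+P$ and $\hat X+P$ have the same roundings, we get $h(\hat X)=h(X)$. Invariance under translation and negation is clear. Next, the chain rule gives
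\begin{align*}
\JJ(X;X+P)&=\JJ(B;X+P)+\JJ(X;X+P\mid B),\\
\JJ(P;X+P)+\JJ(B;X)&=\JJ(B;X+P)+\JJ(P;X+P\mid B),
\end{align*}
where both sides of the second line equal $\JJ(B,P;X+P)$. The first line is finite, and subtracting gives \eqref{eq.h}.
\end{proof}

It follows that $\psi(Z;Y)=h(Z+Y)-h(Y)$ when $h(Y)$ is finite, and that $m\mapsto h(X^{*m})$ is nondecreasing and concave. The \emph{doubling} of $X$ is
\[
k(X)=\psi(X;X)=h(X^{*2})-h(X).
\]
For symmetric $X$ and $b\in\Z$, \eqref{eq.dep} and \eqref{eq.tri} give $\psi(bX;X)\le2|b|\,k(X)$.

Say that $\Omega$ \emph{locates} a tuple $Z$ if each entry of $Z$ has a rounding that is a function of $\Omega$ (and the side information). Put
\[
h(X\rr Z)=\sup\{h(X\mid\Omega):\Omega\text{ locates }Z\}.
\]
This is at most $h(X)$, and it cannot increase when entries are added to $Z$. We call $\Omega$ \emph{optimal} if it attains the supremum up to an error that we may take as small as we like. Only boundedly many such errors occur in any argument, and we suppress them.

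\begin{lemma}\label{lem.nested}
If $\Omega_2$ locates $(X,Z)$, then an optimal $\Omega_1$ for $h(X\rr Z)$ can be generated from $\Omega_2$ with fresh randomness. Furthermore,
\begin{equation}\label{eq.swap}
h(X\rr Z)+h(Y\rr X,Z)=h(Y\rr Z)+h(X\rr Y,Z).
\end{equation}
\end{lemma}
\begin{proof}
Let $\hat X,\hat Z$ be roundings determined by $\Omega_2$. Take any optimal variable for $h(X\rr Z)$, and let $\Omega_1$ be a fresh sample from its law given $(\hat X,\hat Z)$. Then $\Omega_1$ locates $Z$, and $h(X\mid\Omega_1)=h(\hat X\mid\Omega_1)$ is optimal.

Now take $\Omega_2$ optimal for $h(Y\rr X,Z)$. By \eqref{eq.h}, the left side of \eqref{eq.swap} is at most
\[
h(X\mid\Omega_1)+h(Y\mid\hat X,\Omega_1)=h(X\mid\Omega_1)+h(Y\mid\Omega_1)-\inf_{\hat Y}\II(\hat X;\hat Y\mid\Omega_1).
\]
This is at most $\sup_{\hat Y}\bigl(h(Y\mid\Omega_1)+h(X\mid\hat Y,\Omega_1)\bigr)$, and hence at most the right side of \eqref{eq.swap}. The reverse inequality follows by symmetry.
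\end{proof}

For a tuple $\bX=(X_1,\dots,X_m)$, put $h(\bX)=\sum_jh(X_j\rr X_1,\dots,X_{j-1})$. By \eqref{eq.swap} and Lemma \ref{lem.h}, this is unchanged by permutations, sign changes and shears. Hence $h(L\bX)=h(\bX)$ for all $L\in GL_m(\Z)$. Also $h(\bX)\le\sum_jh(X_j)$, with equality for independent entries.

Let $\bX$ consist of $m$ independent copies of a channel $X$ with $h(X)$ finite, and let $L\in GL_m(\Z)$ have rows $L_1,\dots,L_m$. The \emph{nodes} of $X$ with respect to $L$ are the channels $Y_j=(L_j\bX\mid\Omega_j)$, where $\Omega_j$ is optimal for $h(L_j\bX\rr L_1\bX,\dots,L_{j-1}\bX)$ and $\Omega_1$ is trivial. For $L\bX=(X_1+X_2,X_1)$ we call them $X^+=X^{*2}$ and $X^-$. For an integer vector $v$, write $v[X]=\sum v_iX_i$, with independent copies $X_i$ of $X$.

\begin{lemma}\label{lem.nodes}
The nodes have the following properties.
\begin{enumerate}[\rm(i)]
\item $\sum_jh(Y_j)=m\,h(X)$.
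\item $\sum_jh(v[Y_j])\le m\,h(v[X])$ for every $v$.
\item If $b=L^{-1}e_j$, then $\psi(Z;Y_j)\le\sum_i\psi(b_iZ;X)$ for every $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) says that $h(L\bX)=h(\bX)$. For (ii), form $\bX'=\sum v_i\bX_i$ from independent copies of $\bX$. The copies of $\Omega_j$ together locate $L_1\bX',\dots,L_{j-1}\bX'$, so
\begin{equation}\label{eq.term}
h(v[Y_j])\le h(L_j\bX'\rr L_1\bX',\dots,L_{j-1}\bX').
\end{equation}
Now sum over $j$. For (iii), expand $h(L(\bX+Zb))=h(L\bX+Ze_j)$ according to its definition. The $j$th term is at least $h(Y_j+Z)$, and for $i\ne j$ the $i$th term is at least $h(Y_i)$. The total is $h(\bX+Zb)\le\sum_ih(X+b_iZ)$.
\end{proof}

For a single group, all of the above also holds with $h=\HH$, with no limit and with no roundings other than $\hat X=X$. The nodes are then $(L_j\bX\mid L_1\bX,\dots,L_{j-1}\bX)$. We call this the \emph{exact setting}.

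\section{An inequality for sums of dilates}

A Gaussian on $\Z$ spreads out much faster under $X_0+2X_1+\dots+2^uX_u$ than under $X_0+\dots+X_u$. We show that, after passing to nodes, every channel either behaves in this way or has small doubling. This section applies to both the rough and the exact setting.

Let $u$ be a large absolute constant, and put $q=2^u$ and $v=(1,2,\dots,2^u)$. Define
\[
\operatorname{ex}(X)=h(v[X])-h(X^{*(u+1)}).
\]
Let $\mathcal L$ be the set of unimodular integer matrices of size at most $2^q$ with entries bounded by $q$. The \emph{polarisation process} starts at $X_{(0)}=X$. To obtain $X_{(t+1)}$, choose $L\in\mathcal L$ and then an index $j$ uniformly at random, and pass to the $j$th node of $X_{(t)}$. We fix one choice of each node, and assume that $X$ and all the chosen nodes are symmetric. The possible values of the process are the \emph{descendants} of $X$.

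\begin{proposition}\label{prop.dilates}
Let $\e>0$ and $k(X)>0$. There is $t\lesssim_\e1$ such that, with probability at least $0.9$,
\[
k(X_{(t)})\le\operatorname{ex}(X_{(t)})+\e\,k(X).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a stable descendant.} Let $f(Y)$ be either $k(Y)$ or $h(v[Y])-h(Y)$. Then $f(X)\lesssim k(X)$, and $f(X_{(t)})$ is a nonnegative supermartingale by Lemma \ref{lem.nodes}. Put $g_t=f(X_{(t)})^{1/2}$, and let $\E_t$ denote expectation given the process up to time $t$. For $r\le2q$,
\[
\E_t(g_{t+r}-g_t)^2\le2g_t(g_t-\E_tg_{t+2q}),\qquad\sum_t\E(g_t-g_{t+2q})\le2q\,g_0.
\]
Each path of length $2q$ has probability $\gtrsim1$. So pigeonholing and Markov's inequality give, for any $\e'>0$, a time $t\lesssim_{\e'}1$ at which the following holds with probability at least $0.9$: both functions $f$ vary by at most $\e'k(X)$ over all descendants of $Y=X_{(t)}$ within $2q$ steps.

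Fix such a $Y$ and put $k=k(Y)$. Until the end of the proof, we omit errors $O(\e'k(X))$. All the descendants $Y'$ used below then satisfy
\begin{equation}\label{eq.log}
h(Y'^{*2^a})=h(Y')+ak,\qquad h(Y'^-)=h(Y')-k
\end{equation}
for the values of $a$ that occur.

\emph{Step 2: rows and columns.} Take an $m\times m$ array of copies of such a $Y'$, with $m$ a power of two, and let $S$ be its total sum. Let $L\in\mathcal L$ have first row $(1,\dots,1)$ and size $m$. Let $U$ be $L_2$ applied to the vector of row sums, and let $V$ be an integer combination of the column sums. We claim that
\begin{equation}\label{eq.indep}
h(U\rr V,S)=h(U\rr S).
\end{equation}
Let $Y_j$ be the nodes of $Y'$ with respect to $L$. By \eqref{eq.log}, $\sum_jh(Y_j^{*m})=m\,h(Y'^{*m})$. So equality holds in each instance of \eqref{eq.term} for the vector $(1,\dots,1)$, and in particular $h(Y_2^{*m})=h(U\rr S)$. But $Y_2^{*m}$ is $U$ conditioned on variables that locate all the column sums, so $h(Y_2^{*m})\le h(U\rr V,S)$. This proves \eqref{eq.indep}.

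\emph{Step 3: copies with the same side information.} Let $A$ be a node of $Y$. Let $A'$ be a conditionally independent copy of $A$ with the \emph{same} side information, and put $s=h(A-A')-h(A)$. We claim that
\begin{equation}\label{eq.same}
s\ge k/16.
\end{equation}
Take independent copies $A_1,\dots,A_4$ of the channel $A$, with sum $S$, and put
\[
U=A_1+A_2,\qquad V=A_1+A_3,\qquad Z=A_3'-A_2'.
\]
By \eqref{eq.indep}, $h(V\rr U+Z,S)\ge h(V\rr U,S)=h(V\rr S)$. Hence \eqref{eq.swap} gives $h(U+Z\rr S)=h(U+Z\rr V,S)$. The left side is at least $h(A^-+Z)$, as we see by conditioning on $A_2$, $A_3$ and the variable that locates $A_1+A_4$ in the definition of $A^-$. The right side is at most $h(A_2-A_3+Z)$, which is at most $h(Z)+2s$ by \eqref{eq.dep}. Since $Z=A^+$ as a channel, we obtain $\psi(A^-;A^+)\le2s$. By \eqref{eq.log} and \eqref{eq.tri},
\[
h(A)+2k=h((A^-)^{*8})\le h(A^+)+16s=h(A)+k+16s.
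\]

\emph{Step 4: adding two forms gains entropy.} Take copies $Y_x$ of $Y$ indexed by $x\in\{0,1\}^q$, with sum $S$. For $I\subset\{1,\dots,q\}$ put $U_I=\sum_x(\sum_{i\in I}x_i)Y_x$. Let $I,I'$ be disjoint nonempty sets of the same size, and write
\[
U=U_I,\quad V=U_{I'},\quad Z=U+V,\quad h_0=h(U\rr S)=h(V\rr S),\quad g=h(Z\rr S)-h_0.
\]
We claim that $g\ge k/32$. The forms $S,V,U$ are the first rows of a matrix in $\mathcal L$; let $A=(U\mid\Omega_2)$ be the third node. Grouping the $Y_x$ according to $(x_I,x_{I'})$, we see from \eqref{eq.indep} that $h(A)=h_0$. Use Lemma \ref{lem.nested} to generate from $\Omega_2$ a variable $\Omega_1$ that locates $S$ and has $h(V\mid\Omega_1)=h_0$. We include $\Omega_1$ in $\Omega_2$.

Since $h(U\mid\Omega_1)\le h_0=h(U\mid\Omega_2)$, \eqref{eq.h} provides a rounding $\hat U$ with $\II(\hat U;\Omega_2\mid\Omega_1)=0$. As $\Omega_2$ locates $V$, it follows that $h(Z\mid\hat U,\Omega_1)=h(V\mid\hat U,\Omega_1)=h_0$. So there is a rounding $\hat Z$ with $\II(\hat U;\hat Z\mid\Omega_1)\le g$. Let $(U',\hat U',\hat Z')$ be a conditionally independent copy of $(U,\hat U,\hat Z)$ given $\Omega_2$. Then
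\[
\II(\hat U,\hat U';\hat Z'\mid\Omega_1)\le\II(\hat U';\hat Z'\mid\Omega_1)+\II(\hat U;\Omega_2\mid\Omega_1)\le g.
\]
The variable $\hat U-\hat U'$ is a rounding both of $U-U'$ and of $Z-\hat Z'$. Therefore
\[
h(U-U'\mid\Omega_2)\le h(\hat U-\hat U'\mid\Omega_1)\le h(\hat U-\hat U'\mid\hat Z',\Omega_1)+g\le h(Z\mid\Omega_1)+g\le h_0+2g.
\]
The claim now follows from \eqref{eq.same}.

\emph{Step 5: conclusion.} By \eqref{eq.log}, $h(U_{\{1\}}\rr S)=h(Y)+(q-2)k$. Applying Step 4 $u$ times, we find that $U=U_{\{1,\dots,q\}}$ satisfies
\[
h(U)\ge h(Y)+(q-2+u/32)k.
\]
Expand the coefficients in binary to write $U=\sum_{a=0}^u2^aZ_a$, where each $Z_a$ is a sum of some of the $Y_x$. Put $b=\lceil\log_2(u+1)\rceil$ and $Y'=Y^{*2^{q+b}}$. By concavity and \eqref{eq.log}, $\psi(2^aZ_a;2^aY')\le\psi(Z_a;Y')\le2^{1-b}k$. So \eqref{eq.dep} gives $h(U)\le h(v[Y'])+2k$. By Step 1,
\[
h(v[Y])-h(Y)=h(v[Y'])-h(Y')\ge(u/32-b-4)k.
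\]
Since $h(Y^{*(u+1)})\le h(Y)+bk$, we get $\operatorname{ex}(Y)\ge k$ if $u$ is large. It remains to take $\e'$ small in terms of $\e$.
\end{proof}

\section{Proof of Theorem \ref{thm.ap}}

We first show that a set on which multiplication by $2$ acts, up to errors, as a symmetry can be enlarged to a set that is almost closed under addition and under the tower. The cost is polynomial in the precision.

\begin{proposition}\label{prop.closure}
Let $G=\F^m$ with $m\le n$, and let $\theta$ be a permutation of the coordinates. Let $E,N\subset G$ be symmetric $\theta$-invariant sets containing $0$, with $\theta x-2x\in N$ for all $x\in E$. Let $(\Gamma_t)$ be a tower of height $d$, and let $n^{-1/2}\le\e\le1/2$.

Then there are an integer $\rho\le\e^{-O(1)}$ depending only on $\e$, elements $\gamma_1,\dots,\gamma_\rho\in\Gamma_0$, and a symmetric set $V$ with
\[
E\subset V\subset\gamma_1E+\dots+\gamma_\rho E,
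\]
such that, for each $\gamma\in\Gamma_d$ and $a\in\Z$, the set $V+\gamma\theta^aV$ is covered by $|G|^\e$ translates of $V+\rho(\Gamma_0N)$.
\end{proposition}

By iteration, a sum of $j$ sets of the form $\gamma\theta^aV$ is then covered by $|G|^{j\e}$ translates of $V+j\rho(\Gamma_0N)$.

We need some terminology for the proof. Let $\psi_\rho$ be defined using the sets $\cN_\rho=\rho(\Gamma_1^{(\rho)}N)$. Let $\Gamma_t'$ be the set of maps $\gamma\theta^a$ with $\gamma\in\Gamma_t$ and $a\in\Z$. Averages over $\Gamma'_t$ are defined by choosing $\gamma$ and $\theta^a$ uniformly. A \emph{$(\lambda,t)$-test} is a random variable with values in $\gamma_1E+\dots+\gamma_\lambda E$, for some fixed $\gamma_b\in\Gamma_t$. A channel $X$ is \emph{$(\beta,\lambda,t,\rho)$-good} if:
\begin{enumerate}[(a)]
\item each element of $\Gamma'_t$ moves $X$ by at most $\eta$;
\item each conditional law of $X$ is supported in a set $\gamma_1E+\dots+\gamma_\rho E$ with $\gamma_b\in\Gamma_1^{(\rho)}$;
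\item $\psi_\rho(X;X)\le\beta$, and $\psi_\rho(Z;X)\le\beta$ for every $(\lambda,t)$-test $Z$.
\end{enumerate}

\begin{lemma}\label{lem.halve}
There is an absolute integer $C$ with the following property. Suppose that $p\ge C$, $\beta\ge1$, $\lambda\le\rho$ and $1\le t\le d-C$. If there is a $(\beta,\lambda,t,\rho)$-good channel, then there is a $(\beta/2,\lfloor\lambda/C\rfloor,t+C,C\rho)$-good channel.
\end{lemma}
\begin{proof}
Suppose not, and take a counterexample for each $C=i$. Pass to the limit as in \S\ref{sec.rough}, using the sets $\cN_{a\rho}$ and the normalisation $\beta$, with the given good channel as $P$. Call a channel \emph{invariant} if, for some fixed $a$, each element of $\Gamma'_{t+a}$ moves it by at most $a\eta$. Since $\eta\log|G|\to0$, these distances are invisible in the limit. Elements of $\Gamma'_t$ carry roundings to roundings, so they preserve $h$ and $\psi$.

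The nodes of an invariant channel can be chosen invariant. Indeed, we may assume that the side information is the conditional law itself. Take a rule that produces an optimal $\Omega_j$ from $\bX$ and its side information, and let it reveal $\bX$ wherever it is undefined. Choose $\gamma\in\Gamma'_{t+a}$ at random, apply the rule to $\gamma^{-1}\bX$, and record $\gamma$. The resulting node is within $O_a(\eta)$ of the average of the old node over $\Gamma'_{t+a}$, so it is optimal and invariant.

Let $M$ be a large constant. We first find an invariant channel $X$ with
\begin{equation}\label{eq.absorb}
k(X)\le3,\qquad\psi(Z;X)\le2/M\quad\text{for all $(\lfloor\lambda/M\rfloor,t+1)$-tests }Z.
\end{equation}
Start with $X=P$. If a test $Z$ violates \eqref{eq.absorb} at the $j$th stage, add to $X$ the average of $Z$ over $\Gamma'_{t+j}$. This keeps $X$ invariant and raises $h(X)$ by more than $2/M$. During the first $M$ stages, the sum of the added terms is a $(\lambda,t)$-test for each value of the side information. Hence $h(X)\le h(P)+1$, and the procedure stops in fewer than $M$ stages. By \eqref{eq.tri} we also have $h(X^{*2})\le h(P)+3$, so $k(X)\le3$.

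Now run the polarisation process from $X$, with invariant nodes. Every descendant $Y$ satisfies (b) with a fixed multiple of $\rho$. So $2^aY$ is a rounding of $\theta^aY$, which equals $Y$ as a channel, and hence $\operatorname{ex}(Y)=0$. By Proposition \ref{prop.dilates}, some descendant $Y$ has $k(Y)\le1/4$, and it is reached in a number of steps bounded independently of $M$. By Lemma \ref{lem.nodes}(iii) and \eqref{eq.absorb}, there is an absolute $C'$ such that $\psi(Z;Y)\le C'/M$ for all $(\lfloor\lambda/(C'M)\rfloor,t+1)$-tests. Take $M=4C'$.

Average $Y$ once more, so that (a) holds with $t+O(1)$ in place of $t$. For almost all $i$ in the sense of the ultrafilter, the $i$th term of $Y$ then satisfies the conclusion of the lemma with $C=i$. In particular, the bound for tests holds uniformly, since a sequence of tests violating it would have $\psi(Z;Y)\ge1/2$. This is a contradiction.
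\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.closure}]
Let $j$ be $\lceil\log_2(1/\e)\rceil$ plus a large constant. The zero channel is $(\log|G|,C^j,1,C^j)$-good. After $j$ applications of Lemma \ref{lem.halve}, we have a $(\beta,1,d,C^{2j})$-good channel $X$ with $\beta=2^{-j}\log|G|$. Below, $\psi$ stands for $\psi_\rho$ with various $\rho=O(C^{2j})$. Note that $\Gamma_1^{(\rho)}\subset\Gamma_0$.

By averaging, some conditional law $X_0$ of $X$ has $\psi(X_0;X)+\psi(X;X_0)\le2\beta$. Let $O$ be an optimal rounding of $X_0+X$ for the first of these quantities. Then $\II(X_0;O)$ is the mean, over $z\sim X_0$, of the relative entropy of $(O\mid X_0=z)$ with respect to $O$. Let $V_0$ be the set of $z$ in the support of $X_0$ for which this relative entropy is at most $20\beta$. Then $X_0\in V_0$ with probability at least $0.9$. Using the same rounding rule, we have $\psi(Z;X)\le20\beta$ for \emph{every} $V_0$-valued $Z$.

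Put $V=V_0\cup(-V_0)\cup E$. By (a), (c), \eqref{eq.dep} and \eqref{eq.tri}, every $Z$ with values in $V+\gamma\theta^aV$ has $\psi(Z;X_0)\lesssim\beta$. So there is $O'$ with $\II(Z;O')\lesssim\beta$ such that $Z\in O'+V+\cN_\rho$ with probability at least $0.9$. By data processing, this event has probability at least $e^{-O(\beta)}$ when $Z$ and $O'$ are sampled independently. Thus every subset of $V+\gamma\theta^aV$ has a proportion $e^{-O(\beta)}$ of its points in a single translate of $V+\cN_\rho$. A greedy covering uses at most $e^{O(\beta)}\log|G|\le|G|^\e$ translates.
\end{proof}

From now on $(\Gamma_t)$ is the $\delta$-tower of Theorem \ref{thm.ap}, and we put $\Lambda_i=\Gamma_{id}$. The next lemma is the promised short form of the congruence $\sum x_i^\ell\equiv(\sum x_i)^\ell$. We apply Proposition \ref{prop.closure} twice. The first application provides short representatives modulo $\ell$, and the second stops the errors from accumulating.

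\begin{lemma}\label{lem.divide}
Let $\ell$ be an odd prime, and let $s,\ell\le\delta^{-2}$. Suppose that $x_1+\dots+x_s=0$ and that $x_i^j\in\Lambda_4$ for all $i$ and all $0\le j\le\ell$. Put $z=\sum x_i^\ell$. Then $\Lambda_4$ can be partitioned into at most $p^{\delta^2}$ cells so that, whenever $\gamma,\gamma'$ lie in the same cell, $z(\gamma-\gamma')/\ell$ is a sum of at most $\delta^{-O(1)}$ elements of $\Gamma_1$.
\end{lemma}
\begin{proof}
Let $G=\F^{\ell-1}$, with coordinates indexed by the nonzero residues modulo $\ell$. Put $(\theta y)_a=y_{2a}$ and $\iota(x)=(x,2x,\dots,(\ell-1)x)$, and let
\[
E=\{0\}\cup\bigcup_a\theta^a\iota(\Lambda_4),\qquad N=(\{0\}\cup\ell\cdot\Lambda_4)^{\ell-1},\qquad N_\rho=\rho(\Lambda_1^{(\rho)}N).
\]
For $x\in E$ we have $\theta x-2x\in N$ and $\ell x\in N_\ell$.

Let $m=(10s\ell)^3$ and $\e_2=\delta^2/(10m^3)$. Let $\rho_2$ be the value of $\rho$ that Proposition \ref{prop.closure} assigns to $\e_2$. Put $\e_1=\e_2/\rho_2$, let $\rho_1$ be the value assigned to $\e_1$, and put $\rho_3=8m\rho_1\rho_2$ and $\rho_4=4m\rho_3$. All of $1/\e_i$ and $\rho_i$ are at most $\delta^{-O(1)}$, and so at most $n^{1/10}$ if $c$ is small.

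Apply Proposition \ref{prop.closure} to $E,N,\e_1$ and the tower from $\Lambda_1$ to $\Lambda_2$. This gives a set $V$. Let $\mathcal M$ be the set of maps $\pm x_i^j\theta^a$ with $0\le j\le\ell$, so that $|\mathcal M|\le m$, and let
\[
E'=4m(\mathcal MV)\cap N_{4\rho_4}.
\]
For $x\in E'$ we have $\theta x-2x\in N_{4m\rho_1}$. Apply Proposition \ref{prop.closure} to $E',N_{4m\rho_1},\e_2$ and the tower from $\Lambda_3$ to $\Lambda_4$. This gives a set $V'\supset E'$. It lies in a union of at most $m^{4m\rho_2}$ sums, each of $4m\rho_2$ sets $\gamma\theta^aV$ with $\gamma\in\Lambda_2$. Hence
\begin{equation}\label{eq.cover}
V'\text{ is covered by }|G|^{5m\e_2}\text{ translates of }V+N_{\rho_3}.
\end{equation}
Put $\mathcal D=V'+V'+N_{\rho_3}$. Since $E'\subset N_{4\rho_4}$, we have $\mathcal D\subset N_R$ for some $R\le\delta^{-O(1)}$.

We now consider functions from $\Lambda_4$ to $G$, together with a partition of $\Lambda_4$ that we refine as we go. A function is \emph{short} if it is a sum of at most $m$ terms $\mu r$, with $\mu\in\mathcal M$ and $r$ a $V$-valued function. Write $f\equiv0$ if $f$ is short and, on each cell, takes values in a translate of $\mathcal D$. Write $f\equiv f'$ if $f-f'\equiv0$.

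\smallskip
\textbf{Claim.} Suppose that $f$ is short, and is a sum of at most $m$ terms $\mu f'$ with $\mu\in\mathcal M$ and $f'\equiv0$. Then $f\equiv0$ after splitting each cell into at most $|G|^{7m\e_2}$ parts.
\smallskip

By the covering property of $V'$, we can split each cell into $|G|^{2m\e_2}$ parts, on each of which $f=\mathrm{const}+v'+e$ with $v'\in V'$ and $e\in N_{\rho_4}$. By \eqref{eq.cover}, after a further splitting we have $v'=\mathrm{const}+v+e'$ with $v\in V$ and $e'\in N_{\rho_3}$. Consider the difference of two values of $f-v$ on the same cell. It lies in $4m(\mathcal MV)$ because $f$ is short, and it lies in $N_{4\rho_4}$ because $f-v=\mathrm{const}+e+e'$. So it lies in $E'\subset V'$. Therefore $f=(f-v)+v'-e'+\mathrm{const}$ takes values in a translate of $\mathcal D$, as claimed.

Put $y_i=x_1+\dots+x_i$ and $y_0=0$. We define $V$-valued functions $r^i_{j,k}$ for $j+k\le\ell$, which stand for $y_i^jy_{i-1}^k\iota$. Start with $r^0_{0,0}=\iota$ and $r^0_{j,0}=0$ for $j\ge1$. For $i\ge1$, set $r^i_{0,k}=r^{i-1}_{k,0}$. Then use the covering property of $V$ to choose
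\[
r^i_{j+1,k}\equiv y_ir^i_{j,k},
\]
each time splitting the cells into at most $|G|^{s\e_1}$ parts. We also have $\ell r^i_{j,k}\equiv0$, because $\ell\cdot V\subset N_{\ell\rho_1}$.

Each congruence below costs one use of the Claim. Fix $i$ and omit it. First, $r_{j,k+1}\equiv y_{i-1}r_{j,k}$. This holds for $j=0$ by construction, and follows in general by induction from
\begin{align*}
r_{j+1,k+1}-y_{i-1}r_{j+1,k}={}&(r_{j+1,k+1}-y_ir_{j,k+1})+y_i(r_{j,k+1}-y_{i-1}r_{j,k})\\
&-y_{i-1}(r_{j+1,k}-y_ir_{j,k}).
\end{align*}
Consequently $r_{j+1,k}\equiv r_{j,k+1}+x_ir_{j,k}$. Let $b_{j,a}\in[0,\ell)$ be the residue of $\binom ja$ modulo $\ell$. Pascal's rule and $\ell r_{0,k}\equiv0$ give, by induction on $j$,
\[
r_{j,k}\equiv\sum_{a=0}^jb_{j,a}\,x_i^a\,r_{0,j+k-a}.
\]
For $(j,k)=(\ell,0)$ this reads $r^i_{\ell,0}\equiv r^{i-1}_{\ell,0}+x_i^\ell\iota$. Summing over $i$, we get
\[
z\iota\equiv r^s_{\ell,0}\equiv y_sr^s_{\ell-1,0}=0.
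\]
We have refined the partition at most $m$ times, so it has at most $|G|^{7m^2\e_2}\le p^{\delta^2}$ cells. If $\gamma,\gamma'$ lie in the same cell, then $z\iota(\gamma-\gamma')\in N_{2R}$. Taking the first coordinate proves the lemma, since $\Lambda_1^{(2R+1)}\subset\Gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.ap}]
Put $A=\Lambda_5$ and $s=\lceil\delta^{-3/2}\rceil$. Let $Q_0$ be a product of $r=\lceil2\log_2(1/\delta)\rceil$ distinct primes in $[1/\delta,2/\delta]$. Then $Q_0\le1/\eta$, and $Q_0$ has at least $s$ divisors. Consider the map
\[
A^s\ni x\mapsto\bigl(x_1^e+\dots+x_s^e\bigr)_{e\mid Q_0}.
\]
Choose $s$ distinct divisors $e_j$. The Jacobian $\det(e_jx_i^{e_j-1})$ is a nonzero polynomial of degree less than $Q_0$ in each variable, so it is nonzero on at least half of $A^s$. By B\'ezout's theorem, each fibre of the map contains at most $Q_0^s$ such points. Hence the map takes at least $\frac12(|A|/Q_0)^s>p^{r^K}$ values, if $\delta_0$ is small.

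At most $r^K$ divisors of $Q_0$ have fewer than $K$ prime factors. So there are two points with different images whose power sums agree for all those divisors. The exponents are odd and $A=-A$. We therefore obtain $x_1,\dots,x_{2s}\in A$ such that $\sum x_i^e$ vanishes whenever $e\mid Q_0$ has fewer than $K$ prime factors, but not for all $e\mid Q_0$. Let $e$ be the least divisor with $z=\sum x_i^e\ne0$. It has at least $K$ prime factors, and $\sum x_i^{e/\ell}=0$ for each prime $\ell\mid e$.

Let $Q\ge\delta^{-K}$ be the product of $K$ of these primes, and apply Lemma \ref{lem.divide} to the elements $x_i^{e/\ell}$ for each $\ell\mid Q$. Since $p^{K\delta^2}<|\Lambda_4|$, some $\gamma\ne\gamma'$ share a cell in all $K$ partitions. Put $z'=z(\gamma-\gamma')$ and $w=z'/Q$. For $1\le a\le Q$, partial fractions give $a/Q=\sum_{\ell\mid Q}a_\ell/\ell$ with integers $|a_\ell|\lesssim K/\delta$. So $aw=\sum a_\ell z'/\ell$ is a sum of $O(K^2)\delta^{-O(1)}$ elements of $\Gamma_1$. This is at most $\delta^{-C_0}$, with $C_0$ absolute, if $\delta_0$ is small in terms of $K$.
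\end{proof}

\section{Proof of Theorem \ref{thm.growth}}

In this section we work in the exact setting on $\F$, so $\psi(Z;Y)=\HH(Z+Y)-\HH(Y)$. Call a channel \emph{admissible} if it is symmetric and each element of $\Gamma_1$ moves it by at most $\eta^{1/2}$. We will start from an average over $\Gamma_0$ and form integer combinations and nodes, using at most $\eta^{-1/2}$ copies of it in all. These operations commute with dilations, so all our channels are admissible. The resulting errors in entropy are $n^{O(1)}\eta^{1/2}=o(1)$, and we ignore them.

The plan is to make the doubling smaller and smaller, until it contradicts the following lemma. This is the classical ratio set argument of \cite{BKT,GK}.

\begin{lemma}\label{lem.classical}
If $X$ is admissible and $\sqrt n\le\HH(X)\le0.9n$, then $k(X)\gtrsim\delta^3\HH(X)$.
\end{lemma}
\begin{proof}
Put $k=k(X)$ and $\|\xi\|=\psi(\xi X;X)+k$. By \eqref{eq.dep} and \eqref{eq.tri}, each of $\|\xi\pm\xi'\|$, $\|\xi\xi'\|$ and $\|\xi/\xi'\|$ is at most $\|\xi\|+\|\xi'\|$. Also $\|\gamma\|=2k$ for $\gamma\in\Gamma_1$.

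Start with $B=\Gamma_1$. If the ratio set $(B-B)/(B-B)$ is not $\F$, then it contains some $\xi$ but not $\xi+1$, and so $|B+(\xi+1)B|=|B|^2$. Replacing $B$ by this set multiplies our bound for $\|\cdot\|$ by at most $7$. This can happen at most $\log_2(1/\delta)$ times. Hence $\|\xi\|\lesssim\delta^{-3}k$ for all $\xi\in\F$.

On the other hand, let $\mu,\mu'$ be the conditional laws of two copies $X,X'$. For fixed $x,x'$, the mean over $\xi\in\F^*$ of $\mathbb P(X+\xi X'=x+\xi x')$ is at most $\mu(x)\mu'(x')+2/p$. Put $g=\min\{-\log\mu(X),n\}$ and define $g'$ likewise, so that $\E g=\HH(X)-O(1)$. By Jensen's inequality,
\[
\E_\xi\HH(X+\xi X')\ge\E\min\{g+g',n\}-O(1)\ge\E(g+g'-gg'/n)-O(1)\ge1.1\,\HH(X)-O(1).
\]
So $\|\xi\|\gtrsim\HH(X)$ for some $\xi$.
\end{proof}

Next we pass from small doubling to slow growth over a long range.

\begin{lemma}\label{lem.long}
Let $k(X)=k>0$ and $T\in\mathbb N$. Applying at most $80T^2$ operations $Y\mapsto Y^\pm$ to $X$, we can reach a channel $Y$ with
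\[
\HH(Y^{*2^T})-\HH(Y)\le40Tk,\qquad|\HH(Y)-\HH(X)|\le100Tk.
\]
\end{lemma}
\begin{proof}
Choose the signs at random. Then $\HH(Y)$ is a martingale with steps $\pm k(Y)$, and each $D_j(Y)=\HH(Y^{*2^j})-\HH(Y)$ is a nonnegative supermartingale. Put $\kappa=40Tk$, and let $\tau$ be the first time at which $D_{T+1}\le\kappa$ or $k(Y)>10k$. The quantity
\[
\Phi=\sum_{j=1}^T\max\{\kappa-D_j,0\}\in[0,T\kappa]
\]
is a submartingale. Since $D_j(Y^+)=D_{j+1}(Y)-k(Y)$, before time $\tau$ we have $\Phi(Y)-\Phi(Y^+)\ge\kappa-(T+1)k(Y)\ge\kappa/2$. So $\Phi^2$ grows in expectation by at least $\kappa^2/8$ at each step, and $\E\tau\le8T^2$. The variance of $\HH(Y)$ at time $\tau$ is therefore at most $800T^2k^2$. At time $\tau$, each of the events $\tau>80T^2$, $k(Y)>10k$ and $|\HH(Y)-\HH(X)|>100Tk$ has probability at most $0.1$. Take an outcome that avoids all three.
\end{proof}

Write $B_J(X)=\sum_{a<J}2^aX_a$, with independent copies $X_a$ of a symmetric channel $X$. The increments $\HH(B_{J+1}(X))-\HH(B_J(X))=\psi(X;2B_J(X))$ are nonincreasing in $J$. So, as in Bukh's work on sums of dilates \cite{Bukh},
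\begin{equation}\label{eq.bukh}
\HH(B_J(X))-\HH(X)\lesssim J\,k(X).
\end{equation}

\begin{lemma}\label{lem.slope}
Let $J\ge2$, $B=B_J(X)$ and $\e>0$. There is a descendant $Y$ of $B$, reached in $O_\e(1)$ steps, with
\[
k(Y)\lesssim\frac{\HH(B)-\HH(X)}J+\e\,k(B),\qquad|\HH(Y)-\HH(B)|\lesssim_\e k(B).
\]
\end{lemma}
\begin{proof}
We may assume that $k(B)>0$. Write $Y\preceq Y'$ if $Y=(Y'-f(\Omega)\mid\Omega)$ for some $\Omega$ and $f$. This relation passes to corresponding nodes. With $B'=B_{J+u}(X)$, we have $2^aB\preceq B'$ for $0\le a\le u$. Run the polarisation process from $B$ and from $B'$ with the same random choices, obtaining $Y$ and $Y'$. Then $2^aY\preceq Y'$ for $0\le a\le u$, so
\[
\operatorname{ex}(Y)\le\HH(Y'^{*(u+1)})-\HH(Y^{*(u+1)})\le(u+1)(\HH(Y')-\HH(Y)).
\]
For the last step, note that $\HH(Y')-\HH(Y)=\II(Y';\Omega)$ for the $\Omega$ that gives $Y\preceq Y'$. By Lemma \ref{lem.nodes}(i), this difference is a nonnegative martingale. Its initial value is at most $u(\HH(B)-\HH(X))/(J-1)$. Proposition \ref{prop.dilates} and Markov's inequality now give the first bound. The second holds because each step changes the entropy by $O(k(Y))$, by Lemma \ref{lem.nodes}(i), and multiplies the doubling by at most $O(1)$.
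\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.growth}]
Let $M$ be a large absolute integer, let $c$ be small in terms of $M$, and put $T_0=\log(1/\delta)$. Suppose that the conclusion fails. Let $X$ be the average over $\Gamma_0$ of a uniform element of $B$, and put $h=\HH(X)=\sigma n$ and $k=k(X)$. By Lemma \ref{lem.ruzsa},
\begin{equation}\label{eq.small}
k\le2c\min\{h,\sqrt{hn}/T_0\}.
\end{equation}

\textbf{Claim.} If $X$ is admissible and satisfies \eqref{eq.small} with $k\ge1$, then there is a channel $X'$, built from $O_M(e^{O(T_0^2)})$ copies of $X$, whose entropy $h'$ and doubling $k'$ satisfy
\[
h'\ge0.8h,\qquad h'-h\lesssim_MT_0k,\qquad\frac{k'}{\sqrt{h'}}\le\frac k{2\sqrt h}.
\]

To prove this, put
\[
T=\min\{\lfloor h/(1000k)\rfloor,\lceil20C_0T_0\rceil\},\qquad J=MT,
\]
and let $Y$ be given by Lemma \ref{lem.long}. Thus $|\HH(Y)-h|\le h/10$. Some $i\in[T/2,T)$ has $k(Y^{*2^i})\lesssim k$. The entropy of $Z_i=B_J(Y^{*2^i})$ is nondecreasing in $i$, so \eqref{eq.bukh} gives $\HH(Z_i)-\HH(Y)\lesssim Jk$ for all $i\le T/2$. Since $Z_i^{*2}=Z_{i+1}$, we can fix $i\le T/10$ with $k(Z_i)\lesssim Mk$. Put $\Delta=\HH(Z_i)-\HH(Y)$, so that $0\le\Delta\lesssim Jk$. Lemma \ref{lem.slope} with $\e=M^{-2}$ gives a channel $X'$ with
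\begin{equation}\label{eq.new}
k'\lesssim\Delta/J+k/M,\qquad h'=\HH(Y)+\Delta+O_M(k)\ge0.8h+\Delta.
\end{equation}
Only the last inequality of the Claim remains to be checked.

Suppose first that $T=\lfloor h/(1000k)\rfloor$. Then $J\gtrsim Mh/k$, and
\[
\frac{k'}{\sqrt{h'}}\lesssim\frac{\sqrt\Delta}J+\frac k{M\sqrt h}\lesssim\sqrt{\frac kJ}+\frac k{M\sqrt h}\lesssim\frac k{\sqrt{Mh}}.
\]

Suppose now that $T=\lceil20C_0T_0\rceil$. Apply Theorem \ref{thm.ap} with $K=O(M)$ chosen so that $2^J\le\delta^{-K}$. It expresses $wZ_i$ as a sum of at most $m=\lceil J2^i\delta^{-C_0}\rceil\le2^{T/2}$ terms. Each term is a copy of $Y$ multiplied by an element of $\Gamma_1$, and the same copy may occur many times. By \eqref{eq.dep}, admissibility and concavity,
\[
\HH(Z_i)=\HH(wZ_i)\le\HH(Y^{*m^2})+m\,\psi(Y;Y^{*m})\le\HH(Y)+120Tk.
\]
So $\Delta\le120Tk$, and \eqref{eq.new} gives $k'\lesssim k/M$. In both cases the Claim follows if $M$ is large.

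We now iterate the Claim. Each step halves $k/\sqrt h$ and multiplies $h/k$ by at least $3/2$, so \eqref{eq.small} persists. Since $T_0k\le T_0\sqrt n\cdot k/\sqrt h$, the total increase in entropy is $O_M(cn)$, and the entropy stays below $0.9n$. During the first $\lceil10T_0\rceil$ steps it also stays above $\delta^{O(1)}n\ge n^{3/4}$, and we use at most $\eta^{-1/2}$ copies of the original channel. So Lemma \ref{lem.classical} applies throughout. It gives $k\ge1$, which lets the iteration continue, and $h/k\lesssim\delta^{-3}$. But after these steps $h/k\ge\delta^{-4}$, a contradiction.
\end{proof}

To count how many steps of Theorem \ref{thm.growth} are needed to reach size $p^{3/4}$, put
\begin{equation}\label{eq.F}
\kappa(\sigma)=\min\{\sigma,\sqrt\sigma/\log(1/\delta)\},\qquad F(\sigma)=\log\sigma+\sqrt\sigma\log(1/\delta).
\end{equation}
Then $F'\ge1/(2\kappa)$, and $F$ varies by at most $2\log(1/\delta)$ on $[\delta,1]$.

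\begin{proof}[Proof of Corollary \ref{cor.waring}]
We may assume that $\delta$ is small. Apply Theorem \ref{thm.growth} to the constant tower $\pm H$ and the $H$-invariant sets $B=2^jH$. Here $B+\gamma B=B\pm B$, and $|B-B|\le|B+B|^2/|B|$. So each doubling raises $F(\log_p|B|)$ by $\gtrsim1$, as long as $|B|\le p^{3/4}$. Thus $B=N_0H$ has more than $p^{3/4}$ elements for some $N_0\le\delta^{-O(1)}$. For $\xi\ne0$ we have $|\sum_{x,y\in B}e_p(\xi xy)|\le\sqrt p\,|B|$. Hence each residue has at least $|B|^8/p-p^2|B|^4>0$ representations as a sum of four products of two elements of $B$, and $4N_0^2H=\F$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}

As in \cite{BGK}, we pigeonhole among sets of large Fourier coefficients to find one with additive structure. The Balog--Szemer\'edi--Gowers theorem destroys its multiplicative invariance, and Theorem \ref{thm.sanders} recovers enough of it to build a tower.

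\begin{proof}[Proof of Theorem \ref{thm.main}]
We begin with (ii). Put $K=\exp(n^c)$ and $\delta=n^{-c}$, with $c$ small, and suppose that the bound fails. After dilating $A$ and $B$, we may assume that $1\in A$. Let $U=A/A$, so that $|U^{(j)}|\le K^{2j}|A|$. Define
\[
\varphi_j(z)=\E_{x\in U^{(j)}}\bigl|\E_{y\in B}\,e_p(xyz)\bigr|^2,\qquad\alpha_j=K^{-10^{j+1}},\qquad\Sigma_j=\{z\ne0:\varphi_j(z)\ge\alpha_j\}.
\]
For $x\in U$ we have $\varphi_{j+1}(xz)\ge K^{-2j-2}\varphi_j(z)$. This and Parseval's identity give
\begin{equation}\label{eq.spec}
U\Sigma_j\subset\Sigma_{j+1},\qquad\{z\ne0:\varphi_j(z)\ge\alpha_j^3\}\subset\Sigma_{j+1},\qquad|\Sigma_j|\le\frac p{\alpha_j|B|}.
\end{equation}
Let $J=\lfloor(\log n)/1000\rfloor$ and $K_1=\exp(n^{1/100})$. Then $1/\alpha_j\le K_1$ for $j\le2J$.

By Cauchy--Schwarz, $\E_{x,x'\in A}|\E_{y\in B}\,e_p((x-x')y)|\ge K^{-2}$. Discard the diagonal and write $x'=rx$ with $r\in U$. We find $r\ne1$ with $\varphi_1(1-r)\ge K^{-13}$, so $\Sigma_1$ is nonempty.

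We next arrange that there are $J$ consecutive indices $j\le2J$ with $0<|\Sigma_j|\le p^{2/3}$. If $|\Sigma_J|\le p^{2/3}$, this is already so. Otherwise, expand the square in $\E_{z\in\Sigma_J}\varphi_J(z)\ge\alpha_J$ to find $\xi=y-y'\ne0$ with
\[
\E_{x\in U^{(J)}}\bigl|\E_{z\in\Sigma_J}\,e_p(xz\xi)\bigr|\ge\alpha_J/2.
\]
Now replace $B$ by $\Sigma_J$ and redefine $\varphi_j$ and $\Sigma_j$ accordingly. By \eqref{eq.spec}, the indices $J<j\le2J$ have the required property.

Apart from the first, each of these sets contains a dilate of $U$, and so has size $p^{\sigma_j}$ with $\delta\le\sigma_j\le2/3$. With the notation \eqref{eq.F}, some $j$ satisfies $F(\sigma_{j+2})-F(\sigma_j)\lesssim\log(1/\delta)/J\lesssim c$. Writing $\kappa=\kappa(\sigma_j)$, we get
\[
|\Sigma_{j+2}|\le p^{O(c\kappa)}|\Sigma_j|.
\]
Note that $K_1\le p^{c\kappa}$ for large $p$.

Put $\Sigma=U\Sigma_j\subset\Sigma_{j+1}$. The function $\varphi_{j+1}$ is the Fourier transform of a probability measure, so Cauchy--Schwarz gives $\E_{z,z'\in\Sigma}\,\varphi_{j+1}(z-z')\ge\alpha_{j+1}^2$. By \eqref{eq.spec}, a proportion at least $\alpha_{j+1}^2/2$ of the pairs in $\Sigma^2$ have their difference in $\Sigma_{j+2}\cup\{0\}$. Proposition \ref{prop.bsg} yields $Y\subset\Sigma$ with
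\[
|Y|\ge K_1^{-O(1)}|\Sigma|,\qquad|Y-Y|\le p^{O(c\kappa)}|Y|.
\]

Let $Z\subset\Sigma_j$ be a maximal set for which the dilates $zA$, $z\in Z$, are disjoint. Then $|Z||A|\le|\Sigma|$ and $\Sigma_j\subset ZU$. Hence $|AY|\le|Z||U^{(3)}|\le K_1^{O(1)}|Y|$. By Cauchy--Schwarz,
\[
\sum_{x,x'\in A}|xY\cap x'Y|\ge K_1^{-O(1)}|A|^2|Y|.
\]
So there is $E\subset U$ with $|E|\ge K_1^{-O(1)}|A|$ such that $|Y\cap\gamma Y|\ge K_1^{-O(1)}|Y|$ for all $\gamma\in E$. The triangle inequality of Lemma \ref{lem.ruzsa}, applied through $Y\cap\gamma Y$, gives $|Y-\gamma Y|\le p^{O(c\kappa)}|Y|$ for these $\gamma$. Further applications of that lemma give
\begin{equation}\label{eq.final}
|Y+\gamma Y|\le p^{O(c\kappa)}|Y|\qquad\text{for all }\gamma\in\pm E^{(2)}/E^{(2)}.
\end{equation}

We have $|EE|\le|U^{(2)}|\le K_1^{O(1)}|E|$. By Theorem \ref{thm.sanders}, applied in $\F^*$, the set $E^{(2)}/E^{(2)}$ contains a proper coset progression $H_0\{g_1^{a_1}\cdots g_r^{a_r}:|a_i|\le L_i\}$ of rank $r\le n^{1/10}$ and size at least $\exp(-n^{1/10})|A|$. Put
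\[
\Gamma_t=\pm H_0\{g_1^{a_1}\cdots g_r^{a_r}:|a_i|\le\eta^{2t}L_i\},\qquad0\le t\le5d.
\]
Then $\Gamma_{t+1}^{(\lfloor1/\eta\rfloor)}\subset\Gamma_t$, and $|\gamma\Gamma_t\setminus\Gamma_t|\lesssim r\eta^2|\Gamma_t|$ for $\gamma\in\Gamma_{t+1}$. Also
\[
|\Gamma_{5d}|\ge(\eta^{10d}/3)^r\exp(-n^{1/10})|A|\ge p^{\delta/2}.
\]
So $(\Gamma_t)$ is a $(\delta/2)$-tower. The exponent $\log_p|Y|$ lies in $[\delta/2,2/3]$ and is within a factor $2$ of $\sigma_j$. Theorem \ref{thm.growth} therefore gives $\gamma\in\Gamma_0$ with $\log_p(|Y+\gamma Y|/|Y|)\gtrsim\kappa$. For small $c$ this contradicts \eqref{eq.final}, and (ii) follows.

For a subgroup, (i) is the case $A=H$, $B=\xi H$ of (ii). For a geometric progression, put $N'=\lfloor N/K\rfloor$. Up to an error $O(N')$, the sum $\sum_{j\le N}e_p(\xi g^j)$ equals
\[
\sum_{j\le N}\E_{1\le i,i'\le N'}\,e_p(\xi g^{j+i+i'}).
\]
Apply (ii) for each $j$, with $A=\{g,\dots,g^{N'}\}$ and $B=\xi g^jA$. This gives (i) with $c/2$ in place of $c$.
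\end{proof}

\end{document}
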